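\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\SO}{\mathsf{SO}}
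\newcommand{\Spin}{\mathsf{Spin}}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Pure spinors and odd orthogonal bundles]{Pure spinors, generalized theta
functions, and duality for odd orthogonal bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14H60, Secondary 17B67, 81T40}

\begin{abstract}
This paper gives short proofs of two theorems of Mukhopadhyay and Wentworth.
The first identifies generalized theta functions for twisted spin bundles with
conformal blocks, and yields the formula of Oxbury--Wilson. The second is the
injectivity of the rank-level duality map with spin weights on the projective
line, which we prove in every genus. It follows that the strange duality map
for odd orthogonal bundles is an isomorphism. This contradicts a third
statement of the same authors, and we locate the error in its proof.
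\end{abstract}

\maketitle

\section{Introduction}

Fix a smooth projective complex curve $C$ of genus $g\geq2$ and a point
$p\in C$. For a simply connected group, the generalized theta functions on the
stack of principal bundles over $C$ are the conformal blocks of
Tsuchiya--Ueno--Yamada \cite{TUY} (see Beauville--Laszlo \cite{BL} and
Laszlo--Sorger \cite{LS}). For linear and symplectic groups, the tensor product
of bundles gives a \emph{strange duality} between such spaces, which exchanges
rank and level (Belkale \cite{Be1,Be2}, Marian--Oprea \cite{MO}, Abe
\cite{Abe}). For odd orthogonal groups one must also deal with a second
component of the moduli stack and with spin weights. This case was taken up by
Mukhopadhyay and Wentworth \cite{MW}.

Their paper makes three main assertions about these spaces and their duality,
namely its Theorems 1.1, 1.7 and 1.10. We give shorter proofs of the first two,
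in full generality. The third, which says that strange duality fails, is
incorrect, and we prove the opposite statement. No result of \cite{MW} is used.
The part of that paper which concerns the Hitchin connection is not treated
here.

\subsection{Twisted spin bundles}
Let $\cM^+_{\Spin(m)}$ and $\cM^-_{\Spin(m)}$ be the stacks of special Clifford
bundles with spinor norm $\cO_C$ and $\cO_C(p)$, and let $\cM_m$ be their
disjoint union. They cover the two components $\cM^\pm_{\SO(m)}$ of
$\cM_{\SO(m)}$. A theta characteristic $\kappa$ determines a square root
$\cP_\kappa$ of $(\det R\Gamma(\cE\otimes\kappa))^{-1}$ on $\cM_{\SO(m)}$, the
Pfaffian bundle. It has a section $s_\kappa$ which vanishes exactly where
$H^0(C,\cE\otimes\kappa)\neq0$ \cite{LS}. The pull-back $\cP$ of $\cP_\kappa$
to $\cM_m$ does not depend on $\kappa$.

\begin{theorem}[{\cite[Thm.\ 1.1]{MW}}]\label{thm:theta}
Let $m\geq5$, $\ell\geq1$ and $\fX=(C;p)$. There are natural isomorphisms
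\[
H^0(\cM^-_{\Spin(m)},\cP^{\ell})\simeq\cV^*_{\ell\omega_1}(\fX,\so(m),\ell),
\qquad
H^0(\cM^+_{\Spin(m)},\cP^{\ell})\simeq\cV^*_{0}(\fX,\so(m),\ell).
\]
\end{theorem}

The second isomorphism is the classical one, and our proof gives both at once.

We write a dominant weight of $\so(2r+1)$ as
$\lambda=\sum\lambda(i)\varepsilon_i$, with
$\lambda(1)\geq\dots\geq\lambda(r)\geq0$. It is a \emph{tensor} weight if the
$\lambda(i)$ lie in $\ZZ$, and a \emph{spin} weight if they lie in $\ZZ+\half$.
The set $P_\ell$ of weights of level $\ell$ is defined by
$\lambda(1)+\lambda(2)\leq\ell$. The diagram automorphism $\sigma$ acts on
$P_\ell$ by replacing $\lambda(1)$ with $\ell-\lambda(1)$. The following formula
was conjectured by Oxbury--Wilson \cite{OW} and first proved in \cite{MW}.

\begin{corollary}\label{cor:OW}
For $r\geq2$ and $k=\ell+2r-1$,
\[
\dim H^0(\cM_{2r+1},\cP^\ell)=2(4k^r)^{g-1}
\sum_{\substack{\mu\in P_\ell\\ \mu\ \mathrm{tensor}}}\ \prod_{\beta>0}
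\Bigl(2\sin\frac{\pi(\mu+\rho,\beta)}{k}\Bigr)^{2-2g}.
\]
\end{corollary}

\subsection{Rank-level duality}
Throughout the paper $r,s\geq2$, $a=2r+1$, $b=2s+1$, and
\[
\fa=\so(a),\qquad \fb=\so(b),\qquad \fg=\so(ab)
\]
are taken at levels $b$, $a$ and $1$. The embedding $\fa\oplus\fb\subset\fg$ is
conformal. Let $\fX$ be a smooth stable curve of any genus with $n\geq1$ marked
points. Whenever $\cH_{\lambda_i}\otimes\cH_{\mu_i}$ occurs in the level one
module $\cH_{\Lambda_i}$ for every $i$, there is a \emph{rank-level duality map}
\begin{equation}\label{eq:RL}
\cV_{\vec\lambda}(\fX,\fa,b)\longrightarrow
\cV^*_{\vec\mu}(\fX,\fb,a)\otimes\cV_{\vec\Lambda}(\fX,\fg,1).
\end{equation}

\begin{theorem}\label{thm:RL}
Fix $\fX$ and $\vec\lambda$.
\begin{enumerate}
\item As $(\vec\mu,\vec\Lambda)$ varies, the kernels of the maps \eqref{eq:RL}
have zero intersection.
\item If some $\lambda_i$ is a spin weight with $\sigma\lambda_i\neq\lambda_i$,
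then each map \eqref{eq:RL} is injective.
\end{enumerate}
\end{theorem}

Theorem 1.7 of \cite{MW} is the case of (2) in which the curve is $\PP^1$ and
there are exactly two spin weights, neither fixed by $\sigma$. In that case
$\cV_{\vec\Lambda}$ is a line.

\subsection{Strange duality}
Pulling back $s_\kappa$ by the tensor product
$\cM_{\SO(a)}\times\cM_{\SO(b)}\to\cM_{\SO(ab)}$ gives a map
\[
s_\kappa^*:H^0(\cM_{\SO(a)},\cP_\kappa^{b})^*\longrightarrow
H^0(\cM_{\SO(b)},\cP_\kappa^{a}).
\]
In the same way, $s_\Delta=\sum_\kappa s_\kappa$ gives
$s_\Delta^*:H^0(\cM_a,\cP^b)^*\to H^0(\cM_b,\cP^a)$.

\begin{theorem}\label{thm:SD}
The map $s_\Delta^*$ and all the maps $s_\kappa^*$ are isomorphisms.
\end{theorem}

This contains the equality of dimensions in \cite[Cor.\ 1.2]{MW}. It also agrees
with the duality of spin Chern--Simons theories derived on physical grounds by
Aharony--Benini--Hsin--Seiberg \cite{ABHS}. The conflict with
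\cite[Thm.\ 1.10]{MW} is explained in Section \ref{sec:error}.

\subsection{The method and earlier work}
The only earlier proofs of Theorem \ref{thm:theta} and of rank-level duality
with spin weights that we know are those of \cite{MW}. Ours use the fact that a
maximal isotropic subspace annihilates a unique line in a Fock space (cf.\
Pressley--Segal \cite[Ch.\ 12]{PS}).

For Theorem \ref{thm:theta} we follow the scheme of \cite{BL}, as does
\cite{MW}, and rely on the same general theorems. The saving is that the weight
$\omega_1$ and the Pfaffian bundle are read off from a single map. There is no
twisting of the affine algebra, no Dynkin index computation and no parabolic
moduli stack.

The saving for Theorem \ref{thm:RL} is larger. The proof in \cite{MW} has a
five step reduction, computes high powers of a lowering operator in the Clifford
algebra, and invokes Mukhopadhyay's theorem for tensor weights \cite{Mu}. That
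theorem rests in turn on a comparison of Verlinde formulas. None of this is
needed here. We consider all $\vec\mu$ at once and show that the resulting rank
obeys the factorization rules. It then suffices to apply one Clifford generator
to one vector.

The use of flatness and sewing to reach three point blocks with a weight
$\omega_1$ goes back to Nakanishi--Tsuchiya \cite{NT}, and was developed in
\cite{Abe,Be2,BP,Pa,Mu}. Obtaining those blocks from a single fermion is an idea
used by Wassermann \cite{Wa} in type $A$. Our highest weight vectors are those
of Hasegawa \cite{Has}, written with a relabelling of modes due to Frenkel
\cite{Fr2}. Diagram automorphisms were realized on conformal blocks by
Fuchs--Schweigert \cite{FS}, and were applied to rank-level duality in
\cite{Mu}.

\section{Conformal blocks and Fock spaces}

\subsection{Conformal blocks}
Put $K=\CC((z))$. For a simple Lie algebra $\fs$, let
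$\widehat\fs=(\fs\otimes K)\oplus\CC c$ be the affine algebra. Given a level
$\ell$ and $\lambda\in P_\ell$, let $\cH_\lambda$ be the irreducible integrable
module. Its piece of lowest degree, or \emph{top}, is the finite dimensional
module $V_\lambda$.

A \emph{pointed curve} $\fX$ will be smooth and projective, possibly
disconnected, with a formal coordinate at each marked point. Every component is
assumed to be stable and to contain a marked point. Let $A$ be the ring of
functions that are regular away from the marked points. Then
$\cV_{\vec\lambda}(\fX,\fs,\ell)$ is the space of coinvariants of
$\fs\otimes A$ in $\cH_{\vec\lambda}=\bigotimes_i\cH_{\lambda_i}$, and its dual
is the space of conformal blocks.

For an odd orthogonal algebra all weights are self-dual. The dimensions
$N_g(\vec\lambda)$ for connected curves of genus $g$ then satisfy the
factorization rules \cite{TUY}
\begin{equation}\label{eq:fact}
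N_{g+1}(\vec\lambda)=\sum_\nu N_g(\vec\lambda,\nu,\nu),\qquad
N_0(\vec\lambda',\vec\lambda'')=\sum_\nu
N_0(\vec\lambda',\nu)\,N_0(\nu,\vec\lambda'').
\end{equation}

The Lie algebras $\widehat\fs$ and $\fs\otimes A$ are perfect. Hence two actions
of one of them which agree up to adding scalars are equal. We refer to this as
\emph{perfectness}.

\subsection{Level one modules}
Let $W=\CC^m$ with a nondegenerate symmetric form. For $h\in\{0,\half\}$, give
$W_h=z^hW((z))$ the form $\{u,v\}=\Res\,(u,v)\,dz/z$, and consider the Clifford
relations $uv+vu=\{u,v\}$. Let $F_{1/2}$ be the Clifford module freely generated
by a vector $1$ killed by $z^{1/2}W[[z]]$. For odd $m$, choose a maximal
isotropic subspace $W^+\subset W$ and a unit vector $w_0\perp W^+$. Let $F_0$ be
freely generated by a vector $1$ killed by $W^+\oplus zW[[z]]$ and by
$w_0-1/\sqrt2$. Both Clifford modules are irreducible.

By Frenkel \cite{Fr1} and Kac--Peterson \cite{KP}, $\widehat\so(m)$ acts on $F_h$
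at level one, with $[X,u]=X(u)$ for $u\in W_h$. The even and odd parts of
$F_{1/2}$ are $\cH_0$ and $\cH_{\omega_1}$, with tops $\CC\cdot1$ and
$z^{-1/2}W\cdot1$. The module $F_0$ is irreducible, and its top is the spin
representation.

\subsection{Pure spinors}
Call $L\subset W_h$ \emph{Lagrangian} if it is maximal isotropic and contains
$D=z^{M+h}W[[z]]$ for some integer $M>0$. The vectors of $F_h$ killed by $D$
form a spin module for the finite dimensional space $D^\perp/D$. By the
classical theory of pure spinors \cite{Ch}, the vectors killed by $L$ therefore
form a line $\Omega(L)$, whose annihilator in $W_h$ is $L$. We use three
properties.
\begin{itemize}
\item[(P1)] If $X\in\widehat\so(m)$ and $X(L)\subset L$, then $X$ preserves
$\Omega(L)$.
\item[(P2)] If $u\notin L$ is isotropic, then
$u\,\Omega(L)=\Omega(\CC u+(L\cap u^\perp))$.
\item[(P3)] For $\gamma\in\mathsf O(m)(K)$ there is an invertible operator $U$
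on $F_h$ with $UuU^{-1}=\pm\gamma(u)$, the sign being independent of $u$. It
sends $\Omega(L)$ to $\Omega(\gamma L)$, and conjugation by $U$ lifts
$\Ad\gamma$ to $\widehat\so(m)$.
\end{itemize}
The first two follow from the commutation relations. For (P3), let $L$ be the
annihilator of $1$, and define $U$ by sending $1$ to a generator of
$\Omega(\gamma L)$. The sign is there to match the eigenvalue of $w_0$. The last
claim holds because an operator that commutes with $W_h$ is a scalar.

\section{Uniformization by pure spinors}

\subsection{The affine Grassmannian}
Let $G=\Spin(m)$ and $A=\cO(C-p)$, and let $z$ be a coordinate at $p$. The
affine Grassmannian $\cQ_m$ of $\SO(m)$ parametrizes self-dual
$\CC[[z]]$-lattices $E\subset W((z))$. Gluing $E$ to the trivial bundle on $C-p$
gives an orthogonal bundle $\cE$. Let $w,w'$ be the highest and lowest vectors
in a weight basis of $W$. Put $E^+=W[[z]]$, and let $E^-$ be obtained from $E^+$
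by replacing the generators $w,w'$ with $z^{-1}w,zw'$. We recall three general
theorems.
\begin{itemize}
\item[(U1)] (Uniformization \cite[Lemma 1.2, Prop.\ 1.3, (2.4)]{BLS}.) The
components of $\cQ_m$ are the orbits $\cQ_m^\pm=G(K)E^\pm$, and
\[
\cM^\pm_{\Spin(m)}=G(A)\backslash\cQ_m^\pm,\qquad
\cM^\pm_{\SO(m)}=\SO(m)(A)\backslash\cQ_m^\pm.
\]
\item[(U2)] (Borel--Weil \cite{Ku,Ma}; see also \cite[\S4]{LS}.) Let $\Lambda$
have level one. The $G(K)$-orbit of the highest weight line in
$\PP(\cH_\Lambda)$ has Picard group $\ZZ$. The space of sections of $\cO(\ell)$
on it is dual to the level $\ell$ module $\cH_{\ell\Lambda}$.
\item[(U3)] (\cite[Prop.\ 7.4]{BL}, \cite[Prop.\ 5.1]{LS}.) The ind-group $G(A)$
is integral. A section of a linearized line bundle on an integral ind-scheme,
such as $\cQ_m^\pm$, is therefore $G(A)$-invariant if and only if it is killed
by $\so(m)\otimes A$.
\end{itemize}

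\begin{proof}[Proof of Theorem \ref{thm:theta}]
If $E$ is self-dual, then $z^{1/2}E$ is Lagrangian. This gives an injective
$G(K)$-equivariant map
\[
\Omega:\cQ_m\longrightarrow\PP(F_{1/2}),\qquad E\longmapsto\Omega(z^{1/2}E).
\]
It sends $E^+$ to the line of $1$ and, by (P2), it sends $E^-$ to the line of
$z^{-1/2}w\cdot1$. These are the highest weight lines of $\cH_0$ and
$\cH_{\omega_1}$. So (U2) gives
\[
H^0(\cQ_m^+,\cO(\ell))=\cH_0^*,\qquad
H^0(\cQ_m^-,\cO(\ell))=\cH_{\ell\omega_1}^*\qquad\text{(at level $\ell$).}
\]

If $E\supset z^MW[[z]]$, then $\cE$ contains the fixed subsheaf
$W\otimes\cO_C(-Mp)$, with quotient $E/z^MW[[z]]$. On such lattices $\cP^2$
therefore pulls back to $\det(E/z^MW[[z]])^{-1}$. This is the Pl\"ucker bundle
of a finite dimensional orthogonal Grassmannian, which is the square of the
spinor bundle $\cO(1)$. As the Picard group is $\ZZ$, the bundle $\cP$ pulls
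back to $\cO(1)$.

By (U1) and (U3), the sections of $\cP^\ell$ are thus the elements of $\cH_0^*$,
respectively $\cH_{\ell\omega_1}^*$, that are killed by $\so(m)\otimes A$. By
perfectness the action is the usual one, so these are the conformal blocks.
\end{proof}

\subsection{The Oxbury--Wilson formula}
\begin{proof}[Proof of Corollary \ref{cor:OW}]
The Verlinde formula \cite[Cor.\ 9.8]{Bea} reads
\[
N_g(\lambda)=(4k^r)^{g-1}\sum_{\mu\in P_\ell}\frac{d_{\lambda\mu}}{d_{0\mu}}
\prod_{\beta>0}\Bigl(2\sin\frac{\pi(\mu+\rho,\beta)}{k}\Bigr)^{2-2g},
\]
where, by the Weyl character formula,
$d_{\lambda\mu}=\det\bigl(\sin\frac{2\pi}{k}(\lambda+\rho)(i)\,
(\mu+\rho)(j)\bigr)_{i,j}$. Passing from $\lambda=0$ to $\lambda=\ell\omega_1$
replaces $\rho(1)=r-\half$ with $k-\rho(1)$. This leaves the first row unchanged
if $\mu$ is a tensor weight, and changes its sign if $\mu$ is a spin weight. Now
add $N_g(0)$ and $N_g(\ell\omega_1)$.
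\end{proof}

\section{Highest weight vectors and gauge transformations}

\subsection{The branching rule}\label{sec:branching}
From now on $W=\CC^a\otimes\CC^b$ and $F=F_{1/2}\oplus F_0$. For a Young diagram
$Y$ in an $r\times s$ box, let $Y^T$ be its transpose and let $Y^*$ be the
complement of $Y^T$ in the $s\times r$ box. Write $\lambda\sim\mu$, and call
$\lambda\in P_b(\fa)$ and $\mu\in P_a(\fb)$ \emph{partners}, if $(\lambda,\mu)$
is obtained from some $(Y,Y^T)$ or $(Y+\omega_r,Y^*+\omega_s)$ by applying
$\sigma$ to none, one or both entries. This relation is a bijection between the
two sets of $\sigma$-orbits. Hasegawa's branching rule \cite{Has} is the
multiplicity free decomposition
\begin{equation}\label{eq:branching}
F=\bigoplus_{\lambda\sim\mu}\cH_\lambda\otimes\cH_\mu.
\end{equation}
The tensor weights make up $F_{1/2}$. The summand $(Y,Y^T)$ has the parity of
$|Y|$, and applying $\sigma$ to one entry reverses the parity. The spin weights
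make up $F_0$. Of two spin partners exactly one is fixed by $\sigma$, because
exactly one of $Y$ and $Y^*$ has a full first row.

\subsection{Highest weight vectors}
Choose bases $e_i$ ($|i|\leq r$) of $\CC^a$ and $f_q$ ($|q|\leq s$) of $\CC^b$
with $(e_i,e_{i'})=\delta_{i+i',0}$ and $(f_q,f_{q'})=\delta_{q+q',0}$. For $i>0$
let $e_i$ have weight $\varepsilon_i$. Let the positive root vectors of $\fb$ be
those which raise $q$. For $k\in\ZZ+h$ put
\[
\psi_{i,\,q+bk}=z^k\,e_i\otimes f_q .
\]
Since $b$ is odd, the $\psi_{i,j}$ with $|i|\leq r$ and $j\in\ZZ+h$ form a
topological basis of $W_h$. In this basis $\psi_{i,j}$ is dual to $\psi_{-i,-j}$.

Let $\lambda$ be a weight of $\fa$, not necessarily dominant. Take $h=\half$ if
its coordinates are integers, and $h=0$ otherwise. Put $\lambda(-i)=-\lambda(i)$
and $\lambda(0)=0$. Then $\lambda(i)+j$ vanishes only for $i=j=0$, so
\[
L_\lambda=\text{the closed span of }\{\psi_{i,j}\mid\lambda(i)+j>0\}
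\]
is Lagrangian. Let $v_\lambda$ span $\Omega(L_\lambda)$. By (P2),
\begin{equation}\label{eq:box}
\CC\,v_{\lambda+\varepsilon_i}=\CC\,\psi_{i,\,-\lambda(i)-1/2}\,v_\lambda
\qquad(1\leq i\leq r).
\end{equation}

\begin{lemma}\label{lem:hw}
If $\lambda\in P_b(\fa)$, then $v_\lambda$ is a highest weight vector of a
summand $\cH_\lambda\otimes\cH_\mu$ of $F$.
\end{lemma}

\begin{proof}
The vector $v_0=1$ has weight zero. The vector $v_{\omega_r}$ lies in the top of
$F_0$, and its weight is half the sum of the weights of
$L_{\omega_r}\cap W$. This space is spanned by the $e_i\otimes f_q$ with $q>0$,
or with $q=0$ and $i>0$, so the $\fa$-weight of $v_{\omega_r}$ is $\omega_r$. By
\eqref{eq:box}, every $v_\lambda$ has $\fa$-weight $\lambda$.

A positive root vector of $\widehat\fb$ raises $j$. A positive root vector
$X_\beta z^k$ of $\widehat\fa$ changes $\lambda(i)+j$ by $(\lambda,\beta)+bk$,
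which is nonnegative for $\lambda\in P_b(\fa)$. So both Borel subalgebras
preserve $L_\lambda$, and (P1) applies.
\end{proof}

\subsection{Local gauge transformations}
Call $\gamma\in\SO(b)(K)$ \emph{even} if it lifts to $\Spin(b)(K)$, and
\emph{odd} otherwise. The even elements form a subgroup of index two. Let $\tau$
be the reflection which exchanges $f_s$ with $zf_{-s}$ and fixes $f_q$ for
$|q|<s$. Then $-\tau$ is an odd element of $\SO(b)(K)$. The automorphism
$\Ad\tau$ permutes the simple root spaces of $\widehat\fb$ by $\sigma$. On $W_h$,
\begin{equation}\label{eq:tau}
\tau\ \text{ exchanges }\ \psi_{i,\,x-1/2}\ \text{ and }\ \psi_{i,\,x+1/2}
\quad\text{for }x\in b(\ZZ+h+\half),
\end{equation}
and it fixes the other basis vectors. Thus $\tau L_\lambda$ and $L_\lambda$
contain the same $\psi_{i,j}$ for a given $i$, unless
$\lambda(i)\in b(\ZZ+h+\half)$.

\begin{lemma}\label{lem:sign}
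For $\gamma\in\SO(b)(K)$ there is an invertible operator $U_\gamma$ on $F$,
conjugation by which lifts $\Ad\gamma$ to $\widehat\fg$. Its restriction to
$\cH_\lambda\otimes\cH_\mu$ has the form $1\otimes T_{\lambda,\mu}$, where:
\begin{enumerate}
\item for even $\gamma$, the map $T_{\lambda,\mu}:\cH_\mu\to\cH_\mu$ does not
depend on $\lambda$;
\item for odd $\gamma$, we have $T_{\lambda,\mu}:\cH_\mu\to\cH_{\sigma\mu}$, and
$T_{\sigma\lambda,\mu}=-T_{\lambda,\mu}$ whenever $\lambda$ is a spin weight
with $\sigma\lambda\neq\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\Spin(b)(K)$ is generated by the elements $\exp(X_\beta\otimes f)$,
and the root vectors $X_\beta\otimes f\in\widehat\fb$ are locally nilpotent on
$F$. For even $\gamma$ we take the corresponding product of exponentials.

It remains to treat $\gamma=-\tau$. Let $U$ be the operator given by (P3) for
$\tau$. It commutes with $\widehat\fa$ by perfectness, and it twists the action
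of $\widehat\fb$ by $\sigma$. So it has the stated form.

Let $\lambda$ be a spin weight with $\lambda(1)<b/2$. Its partner $\mu$ is fixed
by $\sigma$. By Schur's lemma $T_{\lambda,\mu}$ and $T_{\sigma\lambda,\mu}$ are
proportional. Since $\tau$ preserves $L_\lambda$ and $L_{\sigma\lambda}$, the
vectors $v_\lambda$ and $v_{\sigma\lambda}$ are eigenvectors of $U$, and it
suffices to compare their eigenvalues. By \eqref{eq:box} we may take
\[
v_{\sigma\lambda}=\Pi\,v_\lambda,\qquad
\Pi=\prod_{\lambda(1)-b<j<-\lambda(1)}\psi_{1,j}.
\]
The factors anticommute, and their number $b-2\lambda(1)$ is even. By
\eqref{eq:tau}, $\tau$ exchanges the two middle factors and fixes the rest.
Hence $U\Pi U^{-1}=-\Pi$, and the eigenvalues are opposite.
\end{proof}

\section{Rank-level duality in every genus}

\subsection{The rank of the duality map}
For a pointed curve $\fX$ with $n$ marked points, let
$\cV(\fX)=\bigoplus_{\vec\Lambda}\cV_{\vec\Lambda}(\fX,\fg,1)$ be the space of
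coinvariants of $\fg\otimes A$ in $F^{\otimes n}$. For $\vec\lambda\sim\vec\mu$,
the decomposition \eqref{eq:branching} gives a pairing
\[
\alpha:\cV_{\vec\lambda}(\fX,\fa,b)\times\cV_{\vec\mu}(\fX,\fb,a)
\longrightarrow\cV(\fX).
\]
Its left kernel $\cZ_{\vec\lambda,\vec\mu}$ is the kernel of \eqref{eq:RL}. Put
$\cZ_{\vec\lambda}=\bigcap_{\vec\mu}\cZ_{\vec\lambda,\vec\mu}$.

For a conformal embedding, $\alpha$ is projectively flat in families of smooth
curves (\cite[\S5]{Be2}, \cite[\S3]{Mu}). So the $\cZ_{\vec\lambda,\vec\mu}$ and
their intersection are horizontal subbundles. For connected $\fX$ the number
\[
R_g(\vec\lambda)=\dim\cV_{\vec\lambda}(\fX,\fa,b)/\cZ_{\vec\lambda}
\]
therefore depends only on the genus and the weights. In this section $N_g$
refers to $\fa$ at level $b$. We have $R_g\leq N_g$, and we must prove equality.

\begin{lemma}\label{lem:gauge}
Let $p_i\neq p_j$ be marked points on the same component of $\fX$. There is
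$\gamma\in\SO(b)(A)$ which is odd at $p_i,p_j$ and even at the other marked
points. The tensor product $U_\gamma$ of the corresponding local operators
induces an automorphism of $\cV(\fX)$. In particular,
$\cZ_{\vec\lambda,\vec\mu}$ is unchanged when $\sigma$ is applied to both
$\mu_i$ and $\mu_j$.
\end{lemma}

\begin{proof}
Every $\Spin(b)$-bundle on a smooth affine curve is trivial \cite{Har}, so the
coboundary $\SO(b)(A)\to H^1(\operatorname{Spec}A,\ZZ/2)$ is onto. Let $\gamma$
map to the class of a double cover branched exactly at $p_i$ and $p_j$. For
$X\in\fg\otimes A$, the operators $U_\gamma XU_\gamma^{-1}$ and $\Ad\gamma(X)$
differ by a scalar, which is zero by perfectness. So $U_\gamma$ acts on the
coinvariants. The last claim follows because $U_\gamma$ has the form
$1\otimes T$ on $\cH_{\vec\lambda}\otimes\cH_{\vec\mu}$.
\end{proof}

\subsection{Sewing}
Let $\widetilde\fX$ have marked points $p_1,\dots,p_n,q',q''$, with $p_1$ and
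$q'$ on the same component. Suppose that gluing $q'$ to $q''$ gives a connected
curve, and let $\fX_t$ be the generic fiber of its smoothing over $\CC[[t]]$.
Extend scalars to $\CC((t))$. The sewing theorem \cite{TUY} gives, for each of
the three Lie algebras, an isomorphism
\[
\cV_{\vec\lambda}(\fX_t)\simeq
\bigoplus_\lambda\cV_{\vec\lambda,\lambda,\lambda}(\widetilde\fX),
\qquad x\longmapsto(x_\lambda).
\]
For a conformal embedding with multiplicity free branching, Boysal--Pauly
\cite[\S\S3--4]{BP} (see also \cite[\S4]{Mu}) show that under these isomorphisms
\begin{equation}\label{eq:sewing}
\alpha(x,y)=\sum_{\lambda\sim\mu}c_{\lambda,\mu}\,\alpha(x_\lambda,y_\mu),
\end{equation}
where each $c_{\lambda,\mu}$ is a nonzero monomial in $t$.

\begin{proposition}\label{prop:fact}
The numbers $R_g(\vec\lambda)$ satisfy the factorization rules \eqref{eq:fact},
whenever all the curves involved are stable and have a marked point.
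\end{proposition}

\begin{proof}
On a disconnected curve $\alpha$ is a tensor product, so ranks multiply. It is
therefore enough to show that $x\in\cZ_{\vec\lambda}$ if and only if
$x_\lambda\in\cZ_{\vec\lambda,\lambda,\lambda}$ for all $\lambda$. The ``if''
part is clear from \eqref{eq:sewing}.

Let $x\in\cZ_{\vec\lambda}$ and $\lambda\sim\mu$. We claim that
\begin{equation}\label{eq:claim}
\alpha(x_\lambda,y)=0\qquad\text{for all }\vec\mu\sim\vec\lambda
\text{ and all }y\in\cH_{\vec\mu,\mu,\mu}.
\end{equation}
If $\sigma\lambda=\lambda$, then $\lambda$ is the only partner of $\mu$, and the
claim follows from \eqref{eq:sewing}. Otherwise \eqref{eq:sewing} gives, for all
such $\vec\mu$ and $y$,
\begin{equation}\label{eq:two}
c_{\lambda,\mu}\,\alpha(x_\lambda,y)
+c_{\sigma\lambda,\mu}\,\alpha(x_{\sigma\lambda},y)=0.
\end{equation}
If $\lambda$ is a tensor weight, the two terms have opposite parity at $q'$.
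They lie in different summands of $\cV(\widetilde\fX)$, so both vanish. If
$\lambda$ is a spin weight, then $\sigma\mu=\mu$. Apply Lemma \ref{lem:gauge} to
$p_1$ and $q'$. By Lemma \ref{lem:sign},
\[
U_\gamma\,\alpha(x_\lambda,y)=\alpha(x_\lambda,Ty),\qquad
U_\gamma\,\alpha(x_{\sigma\lambda},y)=-\alpha(x_{\sigma\lambda},Ty),
\]
with the same vector $Ty\in\cH_{\sigma\mu_1,\mu_2,\dots,\mu_n,\mu,\mu}$ in both
formulas. Equation \eqref{eq:two} for $Ty$ thus says that the difference of the
two terms in \eqref{eq:two} is also zero. This proves \eqref{eq:claim}.

The remaining partners of $(\vec\lambda,\lambda,\lambda)$ have the form
$(\vec\mu,\sigma\mu,\mu)$. Lemma \ref{lem:gauge}, again at $p_1$ and $q'$,
reduces them to those in \eqref{eq:claim}. Hence
$x_\lambda\in\cZ_{\vec\lambda,\lambda,\lambda}$.
\end{proof}

\subsection{Three points on the projective line}

\begin{proposition}\label{prop:pieri}
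For $\lambda,\nu\in P_b(\fa)$ we have
$R_0(\omega_1,\lambda,\nu)=N_0(\omega_1,\lambda,\nu)$. This number is $1$ if
$\nu=\lambda\pm\varepsilon_i$.
\end{proposition}

\begin{proof}
The number $N_0(\omega_1,\lambda,\nu)$ is at most the multiplicity of $V_\nu$ in
$V_{\omega_1}\otimes V_\lambda$ \cite[Prop.\ 4.3]{Bea}. By the Pieri rule this
multiplicity is $1$ if $\nu=\lambda\pm\varepsilon_i$, or if $\nu=\lambda$ and
$\lambda(r)>0$. Otherwise it is $0$. So it suffices to show that $R_0\neq0$ in
these cases.

Let $(\ |\ )$ be a nondegenerate graded pairing on $F_h$ with
$(Xz^l\,v\,|\,v')+(v\,|\,Xz^{-l}\,v')=0$ for $X\in\fg$. It is nondegenerate on
each summand of \eqref{eq:branching}, since these are self-dual and pairwise
nonisomorphic. For $v,v'\in F_h$ and $w\in W$, form the finite sum
\[
\Psi(v\otimes w\otimes v')=\sum_{k\in\ZZ+h}(z^kw\cdot v\,|\,v').
\]
Because $[Xz^l,z^kw]=z^{k+l}Xw$, this form is invariant under $\fg[z,z^{-1}]$,
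which acts on the three factors at $0$, by evaluation at $1$, and at $\infty$.
By \cite[Prop.\ 2.3]{Bea}, such a form extends to a conformal block on
$F_h\otimes\cH_{\omega_1}\otimes F_h$, with $W$ regarded as the top of
$\cH_{\omega_1}$. This top lies in the summand $(\omega_1,\omega_1)$ of
\eqref{eq:branching}.

Suppose that some $\psi_{i,j}v_\lambda$ is a highest weight vector of a summand
$\cH_\nu\otimes\cH_{\mu'}$. Write $\psi_{i,j}=z^kw$, and choose a homogeneous
$v'$ in that summand with $(\psi_{i,j}v_\lambda\,|\,v')\neq0$. Then
$\Psi(v_\lambda\otimes w\otimes v')$ has exactly one nonzero term, so $R_0\neq0$.
It remains to find $\psi_{i,j}$, and by symmetry there are three cases.
\begin{itemize}
\item If $\nu=\lambda+\varepsilon_i$, use \eqref{eq:box} and Lemma \ref{lem:hw}.
\item If $\nu=\lambda$ is a spin weight, use $\psi_{0,0}$. It is invertible and
anticommutes with $L_\lambda$, so it preserves the line of $v_\lambda$.
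\item If $\nu=\lambda$ is a tensor weight with $\lambda(r)>0$, use
$\psi_{0,-1/2}$. Indeed $0<\lambda(i)<b$ for $i>0$, so by \eqref{eq:tau} the
space $\tau L_\lambda$ is obtained from $L_\lambda$ by replacing $\psi_{0,1/2}$
with $\psi_{0,-1/2}$. By (P2) and (P3), $\psi_{0,-1/2}v_\lambda$ is a nonzero
multiple of $U_{-\tau}v_\lambda$. This is a highest weight vector of
$\fa$-weight $\lambda$. \qedhere
\end{itemize}
\end{proof}

\subsection{Proof of Theorem \ref{thm:RL}}
Write $\omega_1^k$ for $k$ copies of $\omega_1$. By Propositions \ref{prop:fact}
and \ref{prop:pieri} and induction on $k$, the numbers $R_0$ and $N_0$ agree on
$(\omega_1^k,\lambda,\nu)$. For $k\geq2$, factorizing in another way gives
\[
\sum_\xi R_0(\omega_1^k,\xi)\,R_0(\xi,\lambda,\nu)
=\sum_\xi N_0(\omega_1^k,\xi)\,N_0(\xi,\lambda,\nu).
\]
Since $0\leq R_0\leq N_0$, it follows that
$R_0(\xi,\lambda,\nu)=N_0(\xi,\lambda,\nu)$ whenever
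$N_0(\omega_1^k,\xi)\neq0$.

A tensor weight $\xi$ is built from $0$ by adding one box at a time inside
$P_b(\fa)$. By Proposition \ref{prop:pieri} and \eqref{eq:fact}, we get
$N_0(\omega_1^k,\xi)\neq0$ for $k=|\xi|+2$. So $R_0=N_0$ on every triple that
contains a tensor weight. On three spin weights both numbers vanish, because the
center of $\Spin(a)$ acts by $-1$.

Thus $R_0=N_0$ on all triples. The factorization rules now give $R_g=N_g$ in
general, which is part (1).

In part (2), the partner $\mu_i$ of $\lambda_i$ is fixed by $\sigma$. By Lemma
\ref{lem:gauge} we may then apply $\sigma$ to any single $\mu_j$ without
changing $\cZ_{\vec\lambda,\vec\mu}$. So all these kernels are equal to their
intersection, which is zero. \qed

\section{Strange duality for odd orthogonal bundles}

\subsection{Comparison of the two dualities}
We return to $\fX=(C;p)$. The tensor product of bundles is induced by the map
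$\phi:\cQ_a\times\cQ_b\to\cQ_{ab}$, $(E,E')\mapsto E\otimes E'$. By (U1), $\phi$
also induces $\cM_a\times\cM_b\to\cM_{ab}$.

\begin{lemma}\label{lem:compare}
We have $\phi^*\cP\simeq\cP^b\boxtimes\cP^a$. If $x\in H^0(\cM_a,\cP^b)^*$ has
zero contraction with $\phi^*\theta$ for every $\theta\in H^0(\cM_{ab},\cP)$,
then $x=0$.
\end{lemma}

\begin{proof}
Consider a component of $\cQ_a\times\cQ_b$, with its base point
$(E,E')=(E^\pm,E^\pm)$, the two signs being independent. The stabilizers of $E$
and $E'$ are maximal parahoric subgroups, and both fix $\Omega(E\otimes E')$. So
this is the highest weight line of a summand $\cH_\lambda\otimes\cH_\mu$, where
$\lambda=0$ or $b\omega_1$ and $\mu=0$ or $a\omega_1$ according to the signs. By
equivariance, $\Omega\circ\phi$ is the orbit map of this line in
$\PP(\cH_\lambda\otimes\cH_\mu)\subset\PP(F_{1/2})$. Hence $\cO(1)$ pulls back
to $\cO(b)\boxtimes\cO(a)$, and pulling back a section means restricting a
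linear form to $\cH_\lambda\otimes\cH_\mu$. Under Theorem \ref{thm:theta},
$\phi^*$ is therefore dual to $\alpha$.

Write $x=x'+x''$ with $x'\in\cV_0$ and $x''\in\cV_{b\omega_1}$. The hypothesis
says that $\alpha(x',y)+\alpha(x'',y)=0$ for $y\in\cV_\mu$ and
$\mu\in\{0,a\omega_1\}$. The two terms have opposite parity, so both vanish. By
Theorem \ref{thm:RL}(1), $x'=x''=0$.
\end{proof}

\subsection{Theta characteristics}
The quotient of $\SO(m)(A)$ by the image of $\Spin(m)(A)$ is the group $J_2(C)$
of $2$-torsion line bundles. The bundles $\cP_\kappa$ are the twists of any one
of them by the $2^{2g}$ characters of this quotient
\cite[Lemma 1.2, Prop.\ 5.2]{BLS}. For odd $\ell$, decomposing into characters
gives
\begin{equation}\label{eq:dec}
H^0(\cM_m,\cP^\ell)=\bigoplus_\kappa H^0(\cM_{\SO(m)},\cP_\kappa^\ell).
\end{equation}

Moreover $\phi^*\cP_\kappa\simeq\cP_\kappa^b\boxtimes\cP_\kappa^a$. Indeed, on
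each component the two sides differ by a character of $J_2(C)\times J_2(C)$,
which can be tested on each factor separately. Fix
$\cE'=\cO(jp)\oplus\cO(-jp)\oplus\cO^{b-2}$ with $j=0$ or $1$. As $\cE$ varies,
the Pfaffian of $\cE\otimes\cE'$ is
$(\det R\Gamma(\cE(jp)\otimes\kappa))^{-1}\otimes\cP_\kappa^{b-2}
\simeq\cP_\kappa^b$. The other factor is treated in the same way.

\begin{lemma}\label{lem:basis}
For odd $m\geq5$, the sections $s_\kappa$ form a basis of $H^0(\cM_m,\cP)$.
\end{lemma}

\begin{proof}
In the level one fusion ring $[\omega_1]^2=1$, and the square of the spin weight
is $1+[\omega_1]$. By Theorem \ref{thm:theta} and \eqref{eq:fact}, the dimension
of $H^0(\cM_m,\cP)$ is the sum of the coefficients of $(3+[\omega_1])^g$, which
is $2^{2g}$. By \eqref{eq:dec} it suffices to show that each $s_\kappa$ is
nonzero.

Choose an $\SO(m)$-bundle $\cE$ with $h^0(\cE\otimes\kappa)$ minimal, and
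suppose that $\cE\otimes\kappa$ has a section $u\neq0$. At a general point $q$,
with coordinate $z$, choose a local hyperbolic pair $w,w'$ in $\cE$ with
$(u,w)(q)\neq0$. Replace it with $z^{-1}w,zw'$ to obtain an $\SO(m)$-bundle
$\cE'$. A section $u'$ of $\cE'\otimes\kappa$ has no pole at $q$, by the residue
theorem for the $1$-form $(u,u')$. So $H^0(\cE'\otimes\kappa)$ is a subspace of
$H^0(\cE\otimes\kappa)$, and it does not contain $u$. This contradicts
minimality. Hence $s_\kappa$ does not vanish at $\cE$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:SD}]
Let $x\in\ker s_\kappa^*$, and extend it by zero to the other summands of
\eqref{eq:dec}. Then $x$ has zero contraction with $\phi^*s_{\kappa'}$ for every
$\kappa'$. Lemmas \ref{lem:basis} and \ref{lem:compare} give $x=0$. Exchanging
$a$ and $b$ shows that the transpose of $s_\kappa^*$ is injective too. So
$s_\kappa^*$ is an isomorphism, and so is
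$s_\Delta^*=\bigoplus_\kappa s_\kappa^*$.
\end{proof}

\subsection{The computation on elliptic curves}\label{sec:error}
Theorem 1.10 of \cite{MW} is deduced from Proposition 11.2 of that paper. The
latter concerns a $2\times2$ matrix which a degenerating elliptic curve attaches
to a pair of spin weights $\lambda\neq\sigma\lambda$, and asserts that this
matrix is singular. By Lemma \ref{lem:sign}, used as in the proof of Proposition
\ref{prop:fact}, the matrix is
$\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$ up to rescaling
rows and columns.

The discrepancy comes from the vector $\tilde v$ in \cite[\S11.3]{MW}, which is
required to lie in the top of the summand $\cH_0\otimes\cH_{a\omega_1}$. This
top is
\[
\textstyle\bigwedge^a\CC^a\otimes\{\text{traceless tensors in }S^a\CC^b\}
\ \subset\ \bigwedge^a(z^{-1/2}W).
\]
The vector used in the calculation there has component
$\pm(e_{-r}\wedge\dots\wedge e_r)\otimes f_0^{\,a}$ in $\bigwedge^a(z^{-1/2}W)$.
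Since $f_0$ is not isotropic, $f_0^{\,a}$ is not traceless. So that vector does
not lie in the summand, and the numbers computed from it need not be entries of
the matrix.

\end{document}
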